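# Unitary representations of the homeomorphism groups of the Sierpiński carpet and the Menger curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Sierpiński carpet and the Menger curve are the two universal curves. The first occurs as a Julia set and both occur as boundaries of hyperbolic groups. We determine all unitary representations of their homeomorphism groups. For the carpet, they are sums of representations induced from mapping class groups of punctured spheres. For the Menger curve, they are the representations of the groupoid of all finitely generated groups and their outer isomorphisms. We deduce that both groups have strong property (T), although they are neither non-Archimedean nor Roelcke precompact, and we list their open subgroups.

## Introduction

### Two universal curves and the classification of the representations

Neretin [Ne] and Duchesne and Tarocchi [DT1] identified the homeomorphism groups of the basilica, the rabbits and the airplane. This was recently extended to all hyperbolic quadratic Julia sets [DT2]. These spaces have a dense set of cut points, which organizes them along a tree or a dendrite and makes their homeomorphism groups non-Archimedean. Information about unitary representations follows. For instance, the rabbit groups have the Haagerup property, while the airplane group is oligomorphic and has property (T) [DT1].

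Nothing of this structure remains when there are no local cut points. The basic examples are the **Sierpiński carpet** $\mathbf S$ and the **Menger curve** $\mu$. The carpet is the Julia set of many hyperbolic rational maps [Mi]. A one-dimensional boundary of a hyperbolic group that does not split over a finite or two-ended subgroup is a circle, $\mathbf S$ or $\mu$ [KK]. The Polish groups $\mathrm{Homeo}(\mathbf S)$ and $\mathrm{Homeo}(\mu)$ have positive dimension [Br], so they are not non-Archimedean, and we will see that they are not Roelcke precompact. In this paper we classify their unitary representations.

All representations are unitary, strongly continuous and on separable Hilbert spaces. Every unitary representation of a Polish group is a direct sum of separable ones.

Let $\mathrm{Mod}^\pm_n$ be the extended mapping class group of the sphere with $n\geq0$ marked points. The stabilizer $G_F$ of a set $F$ of $n$ peripheral circles of $\mathbf S$ is an open subgroup that maps onto $\mathrm{Mod}^\pm_n$. Fix such a set $F_n$ for each $n$.

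**Theorem A** (Theorem 2.4). *Every representation of $G=\mathrm{Homeo}(\mathbf S)$ is equivalent to*
$$\bigoplus_{n\geq 0}\mathrm{Ind}_{G_{F_n}}^{G}\sigma_n$$
*for representations $\sigma_n$ of $\mathrm{Mod}^\pm_n$, which are unique up to equivalence. The unitary dual of $G$ is the disjoint union of the unitary duals of the groups $\mathrm{Mod}^\pm_n$.*

For the Menger curve, finite sets of circles are replaced by covering spaces.

**Definition A.** Let $\Pi=\pi_1(\mu)$, and let $\mathcal N$ be the set of normal subgroups of $\Pi$ that correspond to connected regular coverings of $\mu$. The **groupoid of marked groups** has $\mathcal N$ as its set of objects. Its arrows $N\to N'$ are the isomorphisms $\Pi/N\to\Pi/N'$ up to inner automorphisms.

The name comes from the fact that $\mathcal N$ is an increasing union of the usual spaces of marked groups on finitely many generators. Representations of this groupoid are equivariant measurable fields of Hilbert spaces over $\mathcal N$ (Definition 1.4).

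**Theorem B** (Theorem 3.8). *The representations of $\mathrm{Homeo}(\mu)$ are exactly those obtained from representations of the groupoid of marked groups, and this correspondence preserves equivalence and irreducibility. In particular, each pair consisting of a finitely generated group $Q$ and an irreducible representation of $\mathrm{Out}(Q)$ gives an irreducible representation of $\mathrm{Homeo}(\mu)$, and non-isomorphic pairs give inequivalent ones.*

The main difficulty is to show that, in every representation, the vectors with an open stabilizer are dense (Propositions 2.3 and 3.7). This is not formal, since the open subgroups do not form a basis at the identity. We cover the curve by small sets and prove that the projections onto the vectors fixed by the corresponding local subgroups commute. We then show that these local subgroups generate an explicit open subgroup.

The closest earlier classifications concern non-Archimedean groups: automorphism groups of trees by Olshanski [Ol], oligomorphic groups by Tsankov [Ts], and dissociated groups by Barritault, Jahel and Joseph [BJJ]. We take from this line of work the idea of describing representations through products of projections onto fixed vectors. The weak limit arguments are forms of the Mautner phenomenon. The collapse of the topology resembles Megrelishvili's theorem that $\mathrm{Homeo}^+[0,1]$ has no non-trivial representations [Me]. The representations in Theorem A are discrete analogues of those of diffeomorphism groups on configuration spaces [GMS]. Our topological tools are Whyburn's theorem [Wh] and the model of $\mu$ due to Panagiotopoulos and Solecki [PS].

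### Consequences of the classification

Recall that a group has **strong property (T)** if it has a finite Kazhdan set. For oligomorphic groups, and more generally Roelcke precompact groups, property (T) is due to Tsankov, Evans and Ibarlucía [Ts, ET, Ib]. As in [ET, Ib], our Kazhdan sets generate free groups.

**Theorem C** (Theorem 4.1). *Let $G$ be $\mathrm{Homeo}(\mathbf S)$ or $\mathrm{Homeo}(\mu)$. There are $a,b\in G$ such that, in every representation without non-zero invariant vectors, every unit vector $\xi$ satisfies*
$$\|a\xi-\xi\|^2+\|b\xi-\xi\|^2\geq \tfrac12 .$$
*In particular, the homeomorphism group of every Sierpiński carpet Julia set has strong property (T).*

The classification also has purely group-theoretic consequences.

**Corollary D** (Corollary 4.2). *Conjugacy classes of open subgroups of $\mathrm{Homeo}(\mathbf S)$ correspond bijectively to pairs consisting of $n\geq0$ and a conjugacy class of subgroups of $\mathrm{Mod}_n^\pm$. Those of $\mathrm{Homeo}(\mu)$ correspond bijectively to isomorphism classes of pairs consisting of a finitely generated group $Q$ and a subgroup of $\mathrm{Out}(Q)$.*

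**Corollary E** (Corollary 4.3). *Neither group is of type I or Roelcke precompact. The unitary dual of every countable group injects into that of $\mathrm{Homeo}(\mu)$.*

Thus Theorems A and B reduce the problem to discrete groups and groupoids, and one cannot expect a parametrization more explicit than that.

## 1. Independent systems of open subgroups

In this section we set up the part of the argument that is common to both curves. Let $G$ be a Polish group. Given a representation on $\mathcal H$ and a subgroup $K$, we write $\mathcal H^K$ for the space of $K$-fixed vectors and $P_K$ for the orthogonal projection onto it.

### 1.1 Commuting projections

**Lemma 1.1.**

1. *Let $K,L\leq G$. Suppose that $K$ and $L$ commute elementwise, or that there are $k_n\in K$ such that each element of $K\cup L$ lies in $k_nLk_n^{-1}$ for all large $n$. Then $P_K$ and $P_L$ commute.*
2. *Consider finitely many subgroups whose projections commute, divided into $r$ classes. Suppose that each class generates a group whose elements move $\xi$ by at most $\varepsilon$. Then $\xi$ is within $r\varepsilon$ of a vector fixed by all the subgroups.*

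*Proof.* (1) It suffices to show that $P_K$ preserves $\mathcal H^L$. This is clear in the first case. In the second, let $\eta\in\mathcal H^L$ and let $\eta'$ be a weak cluster point of $(k_n\eta)$. Then $\eta'$ is fixed by $K$ and $L$, and $P_K\eta'=P_K\eta$. Hence $P_K\eta=\eta'\in\mathcal H^L$.

(2) The product of the projections in one class is $P_K$, where $K$ is the group that the class generates. Since $P_K\xi$ lies in the closed convex hull of $K\xi$, we have $\|P_K\xi-\xi\|\leq\varepsilon$. Apply the product of these $r$ projections to $\xi$. ∎

**Definition 1.2.** Let $\mathcal S$ be a countable poset in which any two elements have a meet and an upper bound, and let $G$ act on it by automorphisms. An **independent system** is a family $(V_a)_{a\in\mathcal S}$ of open subgroups with the following properties.

1. $V_{ga}=gV_ag^{-1}$. If $a\leq b$, then $V_b\leq V_a$ and $V_b$ fixes $a$.
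2. If $c\leq a$ and $c\leq d$, then $I(a,c,d)=\{g\in V_c\mid ga\wedge d=c\}$ is a single double coset $V_d\,g\,V_a$.

The system is **complete** if $\bigcup_a\mathcal H^{V_a}$ is dense in every representation.

By condition 1, the set $I(a,c,d)$ is always a union of double cosets. For the rest of this section, fix a complete independent system and write $P_a=P_{V_a}$.

**Proposition 1.3.** *In every representation, $P_bP_a=P_{a\wedge b}$.*

*Proof.* Let $c=a\wedge b$ and $\xi\in\mathcal H^{V_a}$. Choose an increasing cofinal sequence $d_n\geq b$, elements $g_n\in I(a,c,d_n)$, and a weak cluster point $\xi'$ of $(g_n\xi)$.

Fix $d\geq c$. By condition 2, the vector $P_dg\xi$ is the same for all $g\in I(a,c,d)$. If $h\in V_c$, then $hd_n\geq d$ for large $n$, and this gives $hg_n\in I(a,c,d)$. Therefore $P_dh\xi'$ does not depend on $h\in V_c$. By completeness $\xi'$ is $V_c$-fixed, so $\xi'=P_c\xi'=P_c\xi$.

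Finally $1\in I(a,c,b)$, so $P_b\xi=P_b\xi'=P_c\xi$. ∎

### 1.2 The groupoid of a system

A **filter** is a non-empty subset of $\mathcal S$ that is closed upwards and under meets. Let $\Omega\subseteq\{0,1\}^{\mathcal S}$ be the space of filters and let $\Omega_a=\{\omega\mid a\in\omega\}$. These compact open sets cover $\Omega$, and $\Omega_a\cap\Omega_b=\Omega_{a\wedge b}$.

The group $V_a$ fixes each $\omega\in\Omega_a$, because it fixes $a\wedge b$ for all $b\in\omega$. So $V_\omega=\bigcup_{a\in\omega}V_a$ is an open normal subgroup of the stabilizer $G_\omega$. We regard a coset $gV_\omega$ as an arrow from $\omega$ to $g\omega$. This defines a groupoid over $\Omega$.

**Definition 1.4.** A **representation $\sigma$ of the groupoid** consists of a $G$-quasi-invariant probability measure $\nu$ on $\Omega$, a measurable field $(\mathcal H_\omega)$ of non-zero Hilbert spaces, and unitaries $\sigma(g,\omega)\colon\mathcal H_\omega\to\mathcal H_{g\omega}$. These are defined for $\omega$ in an invariant conull Borel set, are measurable in $\omega$, and satisfy
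$$\sigma(hg,\omega)=\sigma(h,g\omega)\sigma(g,\omega),\qquad \sigma(g,\omega)=1\ \text{ for } g\in V_\omega .$$

To $\sigma$ we associate the representation of $G$ on $\int^\oplus\mathcal H_\omega\,d\nu$ given by
$$(\pi_\sigma(g)\xi)(g\omega)=\Big(\frac{dg_*\nu}{d\nu}(g\omega)\Big)^{1/2}\sigma(g,\omega)\xi(\omega).$$
It is continuous, since sections supported on $\Omega_a$ are fixed by $V_a$. If $\nu$ is carried by one orbit $G\omega$, then $\pi_\sigma$ is induced from a representation of the countable group $G_\omega/V_\omega$.

**Theorem 1.5.** *Every non-zero representation of $G$ is equivalent to some $\pi_\sigma$. Two representations $\pi_\sigma$ and $\pi_{\sigma'}$ are equivalent if and only if their measures are equivalent and their fields are equivariantly isomorphic almost everywhere. The commutant of $\pi_\sigma$ consists of the bounded measurable equivariant fields of operators.*

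*Proof.* Let $\pi$ be a representation. By Proposition 1.3 the $P_a$ generate a commutative $C^*$-algebra, and $\chi\mapsto\{a\mid\chi(P_a)=1\}$ embeds its spectrum in $\Omega$. By the spectral theorem and completeness, there is a projection-valued measure on $\Omega$ that assigns $P_a$ to $\Omega_a$. It is unique, hence covariant. Decompose $\mathcal H=\int^\oplus\mathcal H_\omega\,d\nu$ accordingly.

Let $\Lambda\leq G$ be countable and dense. The $\Lambda$-orbits in $\Omega$ are the $G$-orbits, because $G=\Lambda V_\omega$. By covariance, $\pi|_\Lambda$ is given by the displayed formula for a measurable cocycle $\sigma$ of $\Lambda$. If $\lambda\in\Lambda\cap V_a$, then $\pi(\lambda)$ is the identity on the range of $P_a$, so $\sigma(\lambda,\omega)=1$ for almost all $\omega\in\Omega_a$.

Only countably many identities are involved, so we may assume that they all hold on an invariant conull Borel set. Put $\sigma(\lambda v,\omega)=\sigma(\lambda,\omega)$ for $v\in V_\omega$. This is a well-defined cocycle of $G$. It is measurable, because on $\Omega_a$ each $g$ may be replaced by one element of $\Lambda\cap gV_a$. The representations $\pi$ and $\pi_\sigma$ agree on $\Lambda$, hence on $G$.

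For the other assertions, it suffices to show that in any $\pi_\sigma$ the projection $P_c$ is multiplication by the indicator of $\Omega_c$. Indeed, intertwiners then intertwine the diagonal algebras and are decomposable.

We know that sections supported on $\Omega_c$ are $V_c$-fixed. Conversely, let $\xi$ be a $V_c$-fixed unit vector. The probability measure $m=\|\xi(\omega)\|^2d\nu$ is $V_c$-invariant. Choose $a\geq c$ with $m(\Omega_a)\geq1-\varepsilon$, and $g\in I(a,c,a)$. Then
$$m(\Omega_c)=m(\Omega_a\cap g\Omega_a)\geq1-2\varepsilon.$$
Hence $\xi$ is supported on $\Omega_c$. ∎

## 2. The Sierpiński carpet

In this section $G=\mathrm{Homeo}(\mathbf S)$. We build a complete independent system indexed by the finite sets of peripheral circles.

### 2.1 The surfaces associated to the carpet

A **carpet** is the complement in the sphere of a sequence of open Jordan discs whose closures are disjoint, whose diameters tend to $0$ and whose union is dense. The boundaries of these discs are the **peripheral circles**. They are the only non-separating circles of the carpet, so homeomorphisms permute them. Whyburn [Wh] proved that any homeomorphism between peripheral circles of two carpets extends to a homeomorphism of the carpets.

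Let $F$ be a finite set of peripheral circles. Collapse each of the other peripheral circles to a point. By Moore's theorem, the quotient $Y_F$ of $\mathbf S$ is a sphere with $|F|$ holes. The collapsed circles form a countable subset $D_F$ of its interior. Each $g\in G$ induces a homeomorphism $g_F\colon Y_F\to Y_{gF}$.

We write $\Sigma=Y_\emptyset$ and $D=D_\emptyset$, and we also view $F$ as a subset of $D$. As usual, collapsing the boundary circles identifies isotopy classes of homeomorphisms $Y_F\to Y_{F'}$ with isotopy classes of homeomorphisms $(\Sigma,F)\to(\Sigma,F')$.

For $U\subseteq Y_F$ open, let $G(U)$ be the group of those $g\in G_F$ that are the identity outside the preimage of a compact subset of $U$.

A **grid** is the $1$-skeleton of a topological triangulation of $Y_F$. Let $C$ be a countable subset of the interior. By Baire's theorem in $\mathrm{Homeo}(Y_F)$, an arbitrarily small homeomorphism moves a given grid off $C$. The same argument, for homeomorphisms fixing a grid pointwise, shows that a grid avoiding $C$ has arbitrarily fine subdivisions avoiding $C$.

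**Lemma 2.1.** *Let $f\colon Y_F\to Y_{F'}$ be a homeomorphism, and let $Z$ be a grid that avoids $D_F\cup f^{-1}D_{F'}$. There is $g\in G$ with $gF=F'$ such that $g_F$ agrees with $f$ on $Z$, is isotopic to $f$, and is arbitrarily close to $f$. If $F=F'$ and $f$ has compact support in $U$, we may take $g\in G(U)$.*

*Proof.* Subdivide $Z$ finely, still avoiding $D_F\cup f^{-1}D_{F'}$. The quotient maps are injective over $Z$ and $fZ$, so $f|_Z$ lifts. For each closed triangle $\Delta$, the preimage of $\Delta$ in $\mathbf S$ is a carpet, and the preimage of $\partial\Delta$ is one of its peripheral circles. The same holds for $f\Delta$. Extend the lift over each $\Delta$ by Whyburn's theorem, using the identity whenever $f|_\Delta$ is the identity.

The resulting $g$ satisfies $g_F\Delta=f\Delta$ for every $\Delta$. So $g_F$ is close to $f$, and it is isotopic to $f$ by the Alexander trick. The claim on supports holds as soon as all triangles that meet the support of $f$ lie in $U$. ∎

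### 2.2 Independence

Let $V_F$ be the group of those $g\in G_F$ for which $g_F$ is isotopic to the identity. Elements of $G$ close to the identity preserve each circle of $F$, and $\mathrm{Homeo}(Y_F)$ is locally contractible [EK]. So $V_F$ is open. By Lemma 2.1, the group $G$ is transitive on the sets $F$ of a given size, and $G_F/V_F\cong\mathrm{Mod}^\pm_{|F|}$.

**Proposition 2.2.** *The groups $V_F$ form an independent system over the finite sets of peripheral circles, ordered by inclusion.*

*Proof.* Condition 1 is clear. Let $F_0\subseteq F\cap E$ and $I=\{g\in V_{F_0}\mid gF\cap E=F_0\}$. Some isotopy of $\Sigma$ fixes $F_0$ and moves $F\setminus F_0$ into $D\setminus E$. By Lemma 2.1, the set $I$ is therefore non-empty.

Let $g,g'\in I$. Choose an isotopy $h_t$ of $\Sigma$, relative to $F_0$, from the identity to $(g'g^{-1})_\emptyset$. The tracks of the points of $gF\setminus F_0$ begin and end outside $E$. After perturbing the isotopy with its ends fixed, they avoid $E$.

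By isotopy extension, there is an isotopy $k_t$ from the identity that fixes $E$ pointwise and agrees with $h_t$ on $gF$. By Lemma 2.1, there is $k\in G$ such that $k_\emptyset$ is isotopic to $k_1$ relative to $E\cup gF$. Then $k\in V_E$, and the isotopy $k_t^{-1}h_t$ shows that $k^{-1}g'g^{-1}\in V_{gF}$. Thus $g'\in V_E\,g\,V_F$. ∎

### 2.3 Completeness

**Proposition 2.3.** *The system $(V_F)$ is complete.*

*Proof.* Fix a vector $\xi$ and $\varepsilon>0$. Choose $\delta>0$ such that every homeomorphism within $\delta$ of the identity moves $\xi$ by at most $\varepsilon$. Let $F$ contain all peripheral circles of diameter greater than $\delta/2$. By compactness, all sufficiently small subsets of $Y_F$ have preimages of diameter at most $\delta$.

Take the barycentric subdivision of a fine triangulation of $Y_F$. For each vertex $u$, let $O_u$ be its open star and let $K_u=G(O_u)$. Color each vertex by the dimension of the simplex of which it is the barycenter. Stars of the same color are disjoint. Hence the groups $K_u$ of one color generate a group whose elements are within $\delta$ of the identity.

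*The projections $P_{K_u}$ commute.* If $u$ and $v$ are not adjacent, their stars are disjoint and the groups commute. If they are adjacent, name them so that either $u$ is an interior vertex or the edge $uv$ lies in the boundary.

Let $\Delta$ be the closed star of $u$. Then $\Delta\setminus O_v$ is the cone from $u$ over an arc $\alpha$ of the link of $u$, and $\alpha$ is disjoint from $O_u\cup O_v$. If $u$ is interior, identify $\Delta$, this cone and $\alpha$ with the unit disc, its upper half and the upper semicircle. If $u$ is on the boundary, use the right half of the same picture, with the vertical diameter in $\partial Y_F$.

In both cases, pushing upwards along vertical segments gives homeomorphisms with compact support in $O_u$ that send the cone into any prescribed neighborhood of $\alpha$. So, for each compact $C\subseteq O_u\cup O_v$, some homeomorphism with compact support in $O_u$ sends $O_v$ to a set containing $C$. This is an open condition, so by Lemma 2.1 it is satisfied by $k_F$ for some $k\in K_u$. Letting $C$ exhaust $O_u\cup O_v$, we obtain a sequence as in Lemma 1.1(1), for $K=K_u$ and $L=K_v$.

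By Lemma 1.1(2), the vector $\xi$ is within $3\varepsilon$ of a vector fixed by the group $W$ generated by all the $K_u$.

*The group $W$ contains $V_F$.* Let $g\in V_F$. By the fragmentation theorem [EK, Corollary 1.3], we can write $g_F=f_m\cdots f_1$, where each $f_i$ has compact support in a star. Choose a grid $Z$ each of whose triangles lies in a star, and such that $Z$ and all the sets $f_i\cdots f_1Z$ avoid $D_F$.

Lemma 2.1 gives $g_i\in W$ such that $(g_i)_F$ agrees with $f_i$ on $f_{i-1}\cdots f_1Z$. Then $(g_m\cdots g_1)^{-1}g$ is the identity over $Z$. It is therefore a product of homeomorphisms each supported over a single triangle, so it lies in $W$. Hence $g\in W$. ∎

Every filter of finite sets has a least element. So $\Omega$ is the countable set of all $F$, and its orbits are indexed by $n=|F|$. Together with Theorem 1.5, the previous propositions give the classification.

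**Theorem 2.4.** *Every representation of $G$ decomposes as $\bigoplus_F\mathcal H_F$, where $g\mathcal H_F=\mathcal H_{gF}$ and $V_F$ acts trivially on $\mathcal H_F$. It is thus $\bigoplus_n\mathrm{Ind}_{G_{F_n}}^G\sigma_n$, for representations $\sigma_n$ of $\mathrm{Mod}^\pm_n$ that are unique up to equivalence. Its commutant is the product of the commutants of the $\sigma_n$.*

## 3. The Menger curve

In this section $G=\mathrm{Homeo}(\mu)$. We follow the same plan, with finite graphs in place of surfaces.

### 3.1 The combinatorial model

Graphs are simple. A homomorphism sends adjacent vertices to adjacent or equal vertices. A **connected epimorphism** is a homomorphism that is surjective on vertices and edges and has connected fibers.

We use the **Menger prespace** $\mathbb M$ of [PS, §§2–3]. It is an inverse limit of finite connected graphs along connected epimorphisms, and so a Cantor set with a closed adjacency relation. A **piece** is a non-empty clopen subset that is connected as a topological graph. A **partition** of a piece is a continuous connected epimorphism onto a finite graph. Every piece has partitions with arbitrarily small fibers. The following facts are proved in [PS].

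- **(M1)** Each point of $\mathbb M$ has at most one neighbor. Identifying neighbors gives a quotient map $\kappa\colon\mathbb M\to\mu$, which sends pieces to continua.
- **(M2)** If $p\colon\mathbb M\to A$ is a partition and $f\colon B\to A$ is a connected epimorphism of finite graphs, there is a partition $q\colon\mathbb M\to B$ with $fq=p$.

Let $\Gamma=\mathrm{Aut}(\mathbb M)$, viewed as a subgroup of $G$. For a piece $L$, let $\Gamma_L$ be the group of automorphisms that are the identity outside $L$. Let $\partial L$ be the set of points of $L$ with a neighbor outside $L$. The next lemma is proved in Appendix A.

**Lemma 3.1.**

1. *Let $p,p'\colon L\to A$ be partitions of a piece, and let $\beta$ be a homeomorphism of $\partial L$ with $p'\beta=p|_{\partial L}$. Then $\beta$ extends to an automorphism $g$ of $L$ with $p'g=p$. In particular, two partitions that agree on $\partial L$ differ by an element of $\Gamma_L$.*
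2. *$\Gamma$ is dense in $G$.*

### 3.2 Coverings and correspondences

A **$Q$-cover** is a principal covering with discrete structure group $Q$. Let $p\colon\mathbb M\to A$ be a partition and let $X_v=\kappa(p^{-1}v)$. These continua cover $\mu$, and their nerve is the graph $A$. Hence a $Q$-cover $\tilde A$ of $A$ pulls back to a $Q$-cover $p^*\tilde A$ of $\mu$, obtained by gluing one copy of $X_v$ for each vertex of $\tilde A$ above $v$.

Since each $X_v$ is connected, $p^*\tilde A$ is connected if and only if $\tilde A$ is. For the same reason, $p^*\tilde A$ determines $\tilde A$ up to isomorphism.

Every $Q$-cover of $\mu$ arises in this way. Indeed, take $p$ so fine that the cover is trivial over the connected set $X_v\cup X_w$ for each edge $vw$. Sections over $X_v$ and $X_w$ then differ by a constant on $X_v\cap X_w$.

The isomorphism class of $p^*\tilde A$ has an open stabilizer in $G$. This is because the cover is pulled back by a nerve map $\mu\to A$, and close maps to a graph are homotopic.

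Call an epimorphism $\Pi\to Q$ **admissible** if it is the monodromy of a connected $Q$-cover. Equivalently, it factors through the surjection $\Pi\to\pi_1(A)$ given by some partition $p$. Let $N_p$ be the kernel of this surjection. Then $\mathcal N$ is the set of normal subgroups that contain some $N_p$. Those containing a fixed $N_p$ form the space of marked quotients of the free group $\pi_1(A)$. By (M2), every finitely generated group is an admissible quotient of $\Pi$.

The group $G$ acts on $\Pi$ by outer automorphisms, and hence on $\mathcal N$. We set
$$V_N=\ker\big(G_N\to\mathrm{Out}(\Pi/N)\big).$$
This is the stabilizer of the isomorphism class of the $\Pi/N$-cover defined by $N$, so it is open.

**Definition 3.2.** Let $\tilde B\to B$ and $\tilde A\to A$ be connected $Q$-covers of finite graphs. A **correspondence** is a $Q$-invariant set $R$ of pairs of vertices $(b,a)\in\tilde B\times\tilde A$, with finitely many orbits, such that:

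1. the sections $R_b\subseteq\tilde A$ and $R^a\subseteq\tilde B$ are non-empty and connected;
2. $R_b\cap R_{b'}\neq\emptyset$ for adjacent $b,b'$, and $R^a\cap R^{a'}\neq\emptyset$ for adjacent $a,a'$.

Join two pairs of $R$ if they agree in one coordinate and are adjacent in the other. Then $R\to R/Q$ is a $Q$-cover of a finite graph. The projections $\beta_R\colon R/Q\to B$ and $\alpha_R\colon R/Q\to A$ are connected epimorphisms, and they pull $\tilde B$ and $\tilde A$ back to $R$.

**Proposition 3.3.** *For each finitely generated group $Q$, the group $G$ is transitive on the isomorphism classes of connected $Q$-covers of $\mu$. Equivalently, it is transitive on the conjugacy classes of admissible epimorphisms $\Pi\to Q$.*

*Proof.* Write the two covers as $q^*\tilde B$ and $p^*\tilde A$. We first build a correspondence.

Let $T\subseteq\tilde B$ be a lift of a spanning tree. Let $S$ be the set of $\gamma\in Q$ such that $\gamma T$ is equal or adjacent to $T$. This is a finite symmetric generating set containing $1$. Define $T'$ and $S'$ in the same way for $\tilde A$. Choose $k$ with $S\subseteq S'^k$ and $S'\subseteq S^k$. The sets $E=S^kT$ and $E'=S'^kT'$ are finite and connected. Let $R=Q\cdot(E\times E')$.

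If $b\in\gamma T$, then $R_b=\gamma S^kE'$. This set is connected, because $sE'\cap E'\supseteq sT'$ for $s\in S$. If $b'$ is adjacent to $b$, then $b'\in\gamma E$, so both $R_b$ and $R_{b'}$ contain $\gamma E'$. By symmetry, $R$ is a correspondence.

By (M2), there are partitions $r,r'\colon\mathbb M\to R/Q$ with $\beta_Rr=q$ and $\alpha_Rr'=p$. The two covers are $r^*R$ and $r'^*R$, and $r$ and $r'$ differ by an element of $\Gamma$ by Lemma 3.1. ∎

### 3.3 Independence

Let $\mathcal S$ be the set of $N\in\mathcal N$ such that $\Pi/N$ is finitely presented, ordered by *reverse* inclusion. It is countable and directed, and the meet of $N$ and $M$ is $NM$.

**Proposition 3.4.** *The groups $(V_N)_{N\in\mathcal S}$ form an independent system.*

*Proof.* Condition 1 is clear. Let $N,M\subseteq N_0$ be in $\mathcal S$, and let $I=\{g\in V_{N_0}\mid gN\cdot M=N_0\}$. Write $\varphi\colon\Pi\to\Pi/N$ and $\psi\colon\Pi\to\Pi/M$ for the quotient maps. The fiber product
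$$E=\Pi/N\times_{\Pi/N_0}\Pi/M$$
is finitely generated, because $\Pi/N_0$ is finitely presented.

For $g\in V_{N_0}$, choose an automorphism $\theta_g$ of $\Pi$ that represents $g$ and induces the identity on $\Pi/N_0$. Then $(\varphi\theta_g^{-1},\psi)$ maps $\Pi$ into $E$. It is onto exactly when $g\in I$, and in that case it is admissible.

Let $g,g'\in I$. By Proposition 3.3, some $k\in G$ carries $(\varphi\theta_g^{-1},\psi)$ to $(\varphi\theta_{g'}^{-1},\psi)$ up to conjugation. The second coordinate shows that $k\in V_M$, and the first shows that $g'^{-1}kg\in V_N$.

To see that $I$ is non-empty, take an admissible epimorphism $(\varphi_1,\psi_1)\colon\Pi\to E$. By Proposition 3.3 we may assume that $\psi_1=\psi$. By the same proposition, $\varphi_1=\varphi\theta^{-1}$ for an automorphism $\theta$ representing some $g\in G$. Since $\varphi_1$ and $\psi$ agree in $\Pi/N_0$, the automorphism $\theta$ induces the identity on $\Pi/N_0$. Thus $g\in I$. ∎

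**Lemma 3.5.** *The groupoid of this system is the groupoid of marked groups.*

*Proof.* Each element of $\mathcal S$ is normally generated by some $N_p$ and finitely many further elements. Hence $N\mapsto\omega_N=\{N_0\in\mathcal S\mid N_0\subseteq N\}$ is a bijection $\mathcal N\to\Omega$, whose inverse takes the union of a filter.

Clearly $V_{\omega_N}\leq V_N$. Conversely, let $g\in V_N$ be represented by an automorphism $\theta$ that is the identity modulo $N$. Choose partitions $p$ and $q$ with $N_p\subseteq N$ and $N_q\subseteq N_p\cap\theta^{-1}N_p$. Choose $x_1,\dots,x_r$ that generate $\Pi$ modulo $N_q$. Let $N_0$ be normally generated by $N_p$ and the elements $x_i^{-1}\theta(x_i)$. Then $N_0\in\omega_N$ and $\theta$ is the identity modulo $N_0$. So $V_N=V_{\omega_N}$.

Finally, by Proposition 3.3, every outer isomorphism $\Pi/N\to\Pi/N'$ is induced by an element of $G$. ∎

### 3.4 Generation by local subgroups

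The following statement plays the role of the fragmentation theorem. We regard an edge as a set of two vertices.

**Proposition 3.6.** *Let $p\colon\mathbb M\to A$ be a partition, where $A$ has at least one edge and no triangle. Let $W$ be generated by the groups $\Gamma_{p^{-1}e}$, for $e$ an edge of $A$. Then $W\supseteq\Gamma\cap V_{N_p}$.*

*Proof.* **Step 1: $W$ contains every $k\in\Gamma$ with $pk=p$.** The boundary of $p^{-1}v$ is the disjoint union of the closed sets of points adjacent to the various $p^{-1}w$. For an edge $e=\{v,w\}$, apply Lemma 3.1 to $p^{-1}v$ and to $p^{-1}w$. We obtain $k_e\in\Gamma_{p^{-1}e}$ that preserves $p$, agrees with $k$ on the endpoints of the edges joining these two fibers, and fixes their other boundary points.

Then $(\prod_ek_e)^{-1}k$ fixes the boundary of every fiber. It is therefore a product of elements of the groups $\Gamma_{p^{-1}v}$, which lie in $W$.

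It now suffices to prove that $pg\in pW$ for all $g\in\Gamma\cap V_{N_p}$.

**Step 2: moves.** Say that two partitions $p_1,p_2\colon\mathbb M\to A$ differ by a *move* if there is an edge $e$ such that they disagree only at points where both take values in $e$. We claim that $p_1\in pW$ then implies $p_2\in pW$.

Let $L=p_1^{-1}e=p_2^{-1}e$. Since $A$ has no triangle, $p_1$ and $p_2$ agree on $\partial L$. So $p_2\in p_1\Gamma_L$ by Lemma 3.1. If $p_1=pw$ with $w\in W$, then $\Gamma_L=w^{-1}\Gamma_{p^{-1}e}w\leq W$, and the claim follows.

**Step 3: good correspondences.** Let $g\in\Gamma\cap V_{N_p}$. Choose a partition through which both $p$ and $pg$ factor, and subdivide each edge of its graph once, assigning each midpoint to one end. By (M2) we get a partition $q\colon\mathbb M\to B$ and connected epimorphisms $f,f'\colon B\to A$ with $p=fq$ and $pg=f'q$.

Let $Q=\pi_1(A)$ and let $\tilde A$ be the universal cover of $A$, which is a tree. Since $g\in V_{N_p}$, the pull-backs of $\tilde A$ by $f$ and $f'$ are the same $Q$-cover $\tilde B$. We thus have equivariant lifts $\tilde f,\tilde f'\colon\tilde B\to\tilde A$ with connected fibers.

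Call a correspondence $R\subseteq\tilde B\times\tilde A$ *good* if $\alpha_Rr\in pW$ for some partition $r\colon\mathbb M\to R/Q$ with $\beta_Rr=q$. This then holds for every such $r$. Indeed, two of them differ by an element of $\Gamma$ that preserves $q$, and such an element lies in $W$ by Step 1.

For $h\in\{f,f'\}$, define a correspondence $R(h)$ as follows. Its section at an original vertex $b$ is $\{\tilde hb\}$. Its section at the midpoint of an edge $bb'$ is $\{\tilde hb,\tilde hb'\}$.

For $R=R(h)$, the maps $\alpha_R$ and $h\beta_R$ disagree only at the classes of pairs $(m,a)$, where $m$ is a midpoint and $a\neq\tilde hm$. Such a pair has exactly two neighbors, with second coordinates $a$ and $\tilde hm$, and the two maps agree on them. Changing the values at these vertices one at a time keeps the map a connected epimorphism and produces a sequence of moves. Hence $R(h)$ is good if and only if $hq\in pW$.

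In particular $R(f)$ is good, and we must show that $R(f')$ is good. Replace each section $R(f)_b$ by its $k$-neighborhood in $\tilde A$. The result is a correspondence that contains $R(f)$, and also $R(f')$ if $k$ is large. So it remains to prove the following.

**Step 4: if $R\subseteq R'$ are correspondences, then one is good if and only if the other is.** Suppose that $R\neq R'$. By connectedness of the sections, there are $(b,a_0)\in R'\setminus R$ and a neighbor $b_0$ of $b$ with $a_0\in R_{b_0}$.

The subtree $R_{b_0}$ contains $a_0$ and meets $R_b$, so it contains the geodesic from $a_0$ to $R_b$. The subtree $R'_b$ also contains this geodesic. Let $a$ be its last vertex outside $R_b$, and let $a_1\in R_b$ be the next one. Then $a$ is adjacent to $R_b$ and $b$ is adjacent to $R^a$. Thus $R\cup Q\cdot(b,a)$ is a correspondence contained in $R'$. By induction on the number of orbits, we may assume that it equals $R'$.

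The neighbors of $(b,a)$ in $R'$ are $(b,a_1)$ and some pairs $(b',a)$ with $b'$ adjacent to $b$. For each such $b'$, the subtree $R_{b'}$ contains $a$ and meets $R_b$, so it contains $a_1$. Build a graph $T$ from $R'/Q$ by replacing each edge from $(b,a)$ to $(b',a)$ with a new vertex $m_{b'}$, joined to $(b,a)$, $(b',a)$ and $(b',a_1)$. Define two maps, which are the identity on the vertices not mentioned:
$$T\to R'/Q,\quad m_{b'}\mapsto(b',a);$$
$$T\to R/Q,\quad m_{b'}\mapsto(b',a_1),\quad (b,a)\mapsto(b,a_1).$$

Both are connected epimorphisms, and they induce the same map $T\to B$. The two induced maps $T\to A$ disagree only at $(b,a)$ and at the vertices $m_{b'}$, where their values are the images of $a$ and $a_1$. Lift $q$ to a partition $\mathbb M\to T$ by (M2). The two resulting partitions $\mathbb M\to A$ differ by a move, so Step 2 concludes the proof. ∎

### 3.5 Completeness

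**Proposition 3.7.** *The system $(V_N)_{N\in\mathcal S}$ is complete.*

*Proof.* Fix $\xi$ and $\varepsilon>0$, and choose $\delta$ as in Proposition 2.3. Let $p\colon\mathbb M\to A$ be a partition with at least one edge, such that all the $X_v$ have diameter at most $\delta/2$.

For $n\geq0$, let $A_n$ be obtained from $A$ by replacing each edge $e=\{v,w\}$ with a path
$$v,\ (e,-n),\ \dots,\ (e,n),\ w.$$
Map $A_0\to A$ by $(e,0)\mapsto v$. Map $A_{n+1}\to A_n$ by $(e,-n-1)\mapsto v$ and $(e,n+1)\mapsto w$. By (M2), there are compatible partitions $p_n\colon\mathbb M\to A_n$ that lift $p$.

The piece $L_{e,j}=p_n^{-1}(e,j)$ does not depend on $n\geq|j|$. Write $L_e[i,j]=L_{e,i}\cup\dots\cup L_{e,j}$ and $S_v=p_0^{-1}v$, and put
$$K_v=\Gamma_{S_v},\qquad K_e=\bigcup_n\Gamma_{L_e[-n,n]}.$$
The groups $K_v$ have pairwise disjoint supports, and so do the groups $K_e$. Each of these two families generates a group whose elements are within $\delta$ of the identity. If $v\notin e$, then $K_v$ and $K_e$ commute.

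Suppose that $v\in e$, say on the negative side. The piece $L=L_e[-1,n+1]$ has two partitions onto an edge, whose first fibers are $L_{e,-1}$ and $L_e[-1,n]$ respectively. They agree on $\partial L$. By Lemma 3.1 there is $k_n\in\Gamma_L\leq K_e$ with
$$k_nS_v=S_v\cup L_e[0,n].$$
Each element of $K_v\cup K_e$ lies in $k_nK_vk_n^{-1}$ for large $n$. By Lemma 1.1, all the projections $P_{K_v}$ and $P_{K_e}$ commute, and $\xi$ is within $2\varepsilon$ of a vector $\xi'$ fixed by all the $K_v$ and $K_e$.

The graph $A_1$ has no triangle, and the $p_1$-preimage of each of its edges lies in some $S_v$ or some $L_e[-1,1]$. By Proposition 3.6, the vector $\xi'$ is fixed by $\Gamma\cap V_{N_{p_1}}$. This subgroup is dense in the open subgroup $V_{N_{p_1}}$, which therefore fixes $\xi'$. ∎

Combining Theorem 1.5 with the results of this section, we obtain the classification.

**Theorem 3.8.** *The map $\sigma\mapsto\pi_\sigma$ is a bijection between equivalence classes of representations of the groupoid of marked groups and equivalence classes of non-zero representations of $\mathrm{Homeo}(\mu)$, and it preserves commutants. The orbits in $\mathcal N$ are the isomorphism classes of finitely generated groups $Q$. The representations carried by the orbit of $N$, with $\Pi/N\cong Q$, are the $\mathrm{Ind}_{G_N}^G\sigma$, where $\sigma$ is a representation of $\mathrm{Out}(Q)$.*

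## 4. Consequences of the classification

In this section $G$ is either $\mathrm{Homeo}(\mathbf S)$ or $\mathrm{Homeo}(\mu)$.

### 4.1 Property (T)

**Theorem 4.1.** *There are $a,b\in G$ such that $\|a\xi-\xi\|^2+\|b\xi-\xi\|^2\geq\frac12$ for every unit vector $\xi$ of every representation with $\mathcal H^G=0$.*

*Proof for the carpet.* Choose four disjoint open discs $A^\pm,B^\pm\subseteq\Sigma$. By Lemma 2.1 there are $a,b\in G$, with $a_\emptyset$ reversing the orientation, such that
$$a_\emptyset(\Sigma\setminus A^-)\subseteq A^+,\qquad b_\emptyset(\Sigma\setminus B^-)\subseteq B^+.$$

Use the decomposition of Theorem 2.4. On $\mathcal H_\emptyset$ the group acts through $\mathrm{Mod}_0^\pm=\mathbf Z/2\mathbf Z$ without invariant vectors, so $a$ acts by $-1$. It therefore suffices to treat a unit vector $\xi\in\bigoplus_{F\neq\emptyset}\mathcal H_F$.

For $U\subseteq\Sigma$, let $T_U$ act on $\mathcal H_F$ by the scalar $|F\cap U|/|F|$. Then $m(U)=\langle T_U\xi,\xi\rangle$ is a probability measure. Since $gT_Ug^{-1}=T_{gU}$ and $\|T_U-\frac12\|\leq\frac12$, we have $|m(gU)-m(U)|\leq\|g\xi-\xi\|$. Hence
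$$1\leq m(A^-)+m(A^+)+\|a\xi-\xi\|,$$
and likewise for $b$. Adding the two inequalities gives $\|a\xi-\xi\|+\|b\xi-\xi\|\geq1$, which implies the claim. ∎

*Proof for the Menger curve.* There are hyperbolic groups with boundary $\mu$ [Ch1, KK]. Let $\Lambda=\langle a,b\rangle$ be a free subgroup of rank two in one of them. It acts on $\mu$ as a convergence group [Bo]: every sequence of distinct elements has a subsequence $(\gamma_n)$, with points $x,y\in\mu$, such that $\gamma_n^{-1}\to y$ locally uniformly on $\mu\setminus\{x\}$.

We claim that, for each $N\in\mathcal S$, we have $N\cdot\gamma N=\Pi$ for all but finitely many $\gamma\in\Lambda$. Otherwise, take a sequence $(\gamma_n)$ of exceptions as above. Let $U$ be a connected open neighborhood of $x$ over which the cover defined by $N$ is trivial. Let $B\subseteq U$ be a small compact neighborhood of $x$.

Since $\mu$ is locally connected and has no local cut points, $\partial B$ lies in a continuum $C\subseteq U\setminus\{x\}$. The closed sets
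$$C_1=B\cup C,\qquad C_2=(\mu\setminus\mathrm{int}\,B)\cup C$$
cover $\mu$ and intersect in $C$. For large $n$, the set $\gamma_n^{-1}C_2$ lies in a small neighborhood of $y$, so the cover defined by $\gamma_nN$ is trivial over $C_2$.

The cover defined by $N\cdot\gamma_nN$ then has sections over both $C_1$ and $C_2$. After a deck transformation they agree on the connected set $C$, and so they give a global section. This cover is connected, so $N\cdot\gamma_nN=\Pi$, a contradiction.

Now let $\eta\in\mathcal H^{V_N}$. Since $V_\Pi=G$, Proposition 1.3 and the claim give $P_NP_{\gamma N}=0$, and hence $\langle\gamma\eta,\eta\rangle=0$, for all but finitely many $\gamma$.

Let $s=a+a^{-1}+b+b^{-1}$. Its norm in the regular representation of $\Lambda$ is $2\sqrt3$ [Ke], so every coefficient of $s^{2n}$ is at most $(2\sqrt3)^{2n}$. Therefore $\langle s^{2n}\eta,\eta\rangle=O((2\sqrt3)^{2n})$. These vectors $\eta$ are dense, so $s$ has norm at most $2\sqrt3$ on $\mathcal H$. Finally,
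$$\|a\xi-\xi\|^2+\|b\xi-\xi\|^2=4-\langle s\xi,\xi\rangle\geq4-2\sqrt3>\tfrac12. \qquad ∎$$

### 4.2 Open subgroups and the size of the dual

**Corollary 4.2.** *For each open subgroup $H\leq G$, there is a unique $\omega\in\Omega$ with $V_\omega\leq H\leq G_\omega$.*

*Proof.* Let $\omega=\{a\in\mathcal S\mid V_a\leq H\}$, and consider the basis vector $\delta_H\in\ell^2(G/H)$. By completeness it is within $\frac12$ of a $V_a$-fixed vector for some $a$. Then $V_a$ moves $\delta_H$ by at most $1<\sqrt2$, so it fixes $\delta_H$. Thus $\omega$ is non-empty, and it is a filter by Proposition 1.3. Clearly $V_\omega\leq H\leq G_\omega$.

Suppose that also $V_{\omega'}\leq H\leq G_{\omega'}$. Then $\omega'\subseteq\omega$. Given $c\in\omega$, choose $a\in\omega'$ with $a\geq c$, and $g\in I(a,c,a)$. Since $g\in V_c\leq H$, it preserves $\omega'$. Hence $c=ga\wedge a\in\omega'$. ∎

As $G_\omega/V_\omega$ is $\mathrm{Mod}_n^\pm$ or $\mathrm{Out}(Q)$, this proves Corollary D.

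**Corollary 4.3.** *The group $G$ is neither of type I nor Roelcke precompact. The unitary dual of every countable group injects into that of $\mathrm{Homeo}(\mu)$. Moreover, $\mathrm{Homeo}(\mu)$ has irreducible representations that are not carried by a single orbit in $\mathcal N$.*

*Proof.* The groups $\mathrm{Mod}_4^\pm$ and $\mathrm{Out}(\mathbf Z^2)$ contain non-abelian free groups, so they are not of type I [Th]. Induction preserves commutants by Theorems 2.4 and 3.8, so $G$ is not of type I either. These infinite discrete groups are quotients of open subgroups of $G$, which is impossible in a Roelcke precompact group.

Every countable group is $\mathrm{Out}(Q)$ for some finitely generated $Q$ [BW]. This gives the second statement.

Finally, isomorphism of marked groups is a non-smooth countable Borel equivalence relation [Ch2]. By the Glimm–Effros dichotomy [HKL], it has a non-atomic ergodic probability measure. A convex combination of its translates under a countable dense subgroup of $G$, with positive weights, is quasi-invariant and ergodic. For this measure, the trivial one-dimensional field gives an irreducible representation by Theorem 1.5. ∎

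## Appendix A. Homogeneity of the Menger prespace

In this appendix we prove Lemma 3.1. The arguments are variants of the lifting property and of the approximate homogeneity theorem of [PS]. We start with a relative form of (M2).

**Lemma A.1.** *Let $p\colon L\to A$ be a partition of a piece, let $f\colon B\to A$ be a connected epimorphism of finite graphs, and let $u\colon\partial L\to B$ be continuous with $fu=p|_{\partial L}$. There is a partition $q\colon L\to B$ with $fq=p$ and $q|_{\partial L}=u$.*

*Proof.* Choose a partition $s\colon\mathbb M\to Z$ so fine that $L=s^{-1}Z_L$ for a subgraph $Z_L$, and that $p$ and $u$ factor through $s$. We keep the names $p$ and $u$ for the induced maps.

Let $Z_L'=\{(z,b)\in Z_L\times B\mid p(z)=f(b)\}$. Two distinct pairs are adjacent when they are adjacent or equal in each coordinate. Both projections of $Z'_L$ are connected epimorphisms.

Form $Z'$ from $Z$ by replacing $Z_L$ with $Z_L'$, and attaching at $(z,u(z))$ each edge that leaves $Z_L$ at $z$. Then $Z'\to Z$ is a connected epimorphism. Lift $s$ to $s'\colon\mathbb M\to Z'$ by (M2), and let $q$ be the second coordinate of $s'|_L$. A point $x\in\partial L$ has a neighbor outside $L$, which forces $q(x)=u(x)$. ∎

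*Proof of Lemma 3.1(1).* We build partitions $p_n,p'_n\colon L\to A_n$ with $p_n'\beta=p_n|_{\partial L}$, starting from $p$ and $p'$. Given $p_n$ and $p_n'$, choose a finer partition $p_{n+1}$ that refines $p_n$. Use Lemma A.1 with $u=p_{n+1}\beta^{-1}$ to lift $p'_n$ to $p'_{n+1}$. At the next step, exchange the roles of the two sides.

We can arrange that the fibers on both sides shrink to points. Each sequence then identifies $L$ with $\varprojlim A_n$. Comparing the two identifications gives $g$. If $\beta$ is the identity, then $g$ extends by the identity to an element of $\Gamma_L$. ∎

*Proof of Lemma 3.1(2).* Let $h\in G$ and $\varepsilon>0$. Choose a partition $p\colon\mathbb M\to A$ whose continua $X_v$ have diameter less than $\varepsilon$. Given another partition $q\colon\mathbb M\to B$, with continua $X'_b$, let
$$B_v=\{b\in B\mid hX'_b\cap X_v\neq\emptyset\}.$$
Each $B_v$ is connected, because $X_v$ is. Take $q$ so fine that each $hX_b'$ has diameter less than $\varepsilon$, and that $B_v$ and $B_w$ are disjoint and non-adjacent unless $v$ and $w$ are equal or adjacent.

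Let $C=\{(b,v)\mid b\in B_v\}$, with adjacency defined as for $Z_L'$ above. The projection $C\to A$ is a connected epimorphism. So is $C\to B$, whose fibers are cliques. Lift $q$ to a partition $r\colon\mathbb M\to C$, and let $p'$ be its second coordinate.

By part (1), there is $g\in\Gamma$ with $pg=p'$. If $r(x)=(b,v)$, then $g(\kappa x)\in X_v$, while $h(\kappa x)$ lies in $hX_b'$, which meets $X_v$. So $g$ is within $2\varepsilon$ of $h$. ∎
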